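# Heat kernel estimates for all isotropic unimodal Lévy processes, and the exact Gaussian constant in Mimica's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mimica estimated the heat kernel of a subordinate Brownian motion under two scaling conditions, with different unspecified constants in the Gaussian terms of his upper and lower bounds. We prove an explicit two-sided estimate for every isotropic unimodal Lévy process, at all times and distances. It needs no further hypothesis and is sharp up to a factor and a spatial dilation that depend only on the dimension. Under a one-sided doubling condition on the Lévy density we also remove the dilation. As a consequence, Mimica's theorem holds with the same constant $1/4$ in both exponents, and this constant is optimal.

## 1. Introduction

### 1.1. Setting

Let $X$ be a Lévy process in $\mathbb R^d$, $d\ge1$, with $\mathbb Ee^{i\xi\cdot X_t}=e^{-t\psi(|\xi|)}$, where
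$$\psi(|\xi|)=a|\xi|^2+\int_{\mathbb R^d}(1-\cos\xi\cdot y)\,\nu(|y|)\,dy .$$
Here $a\ge0$, and the Lévy density $\nu:(0,\infty)\to[0,\infty)$ is nonincreasing. These are the *isotropic unimodal* Lévy processes. The law of $X_t$ consists of a possible atom at $0$ and a radial nonincreasing density $p_t(|x|)$ [W].

We identify radial functions with their profiles and always take left-continuous versions of nonincreasing densities. The closed ball of radius $r$ about $0$ is $B_r$. We write
$$g_s(r)=(4\pi s)^{-d/2}e^{-r^2/4s},\qquad g_0(r)=0\quad(r>0).$$
The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to multiplicative constants.

Every subordinate Brownian motion belongs to this class. If the subordinator has Laplace exponent $\phi(\lambda)=a\lambda+\int(1-e^{-\lambda s})\mu(ds)$, then
$$\psi(|\xi|)=\phi(|\xi|^2),\qquad \nu(r)=\int g_s(r)\,\mu(ds).$$

### 1.2. Previous results

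Put $H(\lambda)=\phi(\lambda)-\lambda\phi'(\lambda)$. Mimica [M, Theorem 1.2] assumes that $a=0$ and that, for some $\alpha_1>0$ and $\alpha_2<2$ and all $x\ge1$,
$$\frac{H(\lambda x)}{H(\lambda)}\ge C_Lx^{\alpha_1}\ \ (\lambda>\lambda_L),\qquad \frac{H(\lambda x)}{H(\lambda)}\le C_Ux^{\alpha_2}\ \ (\lambda>\lambda_U).\tag{1}$$
In a range of $(t,r)$ determined by $\lambda_L$ and $\lambda_U$, he proves that $p_t(r)\asymp\phi^{-1}(1/t)^{d/2}$ if $t\phi(r^{-2})\ge1$. If $t\phi(r^{-2})\le1$, he bounds $p_t(r)$ above and below by multiples of
$$tr^{-d}H(r^{-2})+\phi^{-1}(1/t)^{d/2}\exp\big(-c\,r^2\phi^{-1}(1/t)\big),\tag{2}$$
with $c=a_U$ in the upper bound and $c=a_L$ in the lower bound. These two bounds need not be comparable.

The strongest related results that I know of are the following.

* Bogdan, Grzywny and Ryznar [BGR] obtained sharp estimates for unimodal processes whose exponent has scaling indices strictly between $0$ and $2$. They left the endpoint cases open. Grzywny and Trojan [GT] obtained estimates of this type for general subordinate processes under scaling conditions.
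* Bae, Kang, Kim and Lee [BKKL1, BKKL2] and Chen, Kumagai and Wang [CKW] extended estimates of Mimica's type to symmetric Markov processes, allowing polynomial tails of any order. They assume both lower and upper scaling. The constants in the exponents of their two bounds differ.
* Grzywny, Ryznar and Trojan [GRT] proved $p_t(r)\asymp tr^{-d}\ell(1/r)e^{-t\psi(1/r)}$ for small $t$ and $r$, when $\psi$ is in the de Haan class of a bounded slowly varying function $\ell$. Their bounds for general unimodal processes do not match, and they remark that a unified estimate may be difficult to find even for slowly varying $\psi$. Cho, Kang and Kim [ChKK] treat further kernels of low intensity.
* Particular families of tempered or truncated kernels are treated in [CKK, Sz].

### 1.3. New results

We slice the graph of $\nu$ horizontally at height $u$ and define
$$\rho(u)=\sup\{s:\nu(s)\ge u\},\qquad k(u)=\int_{\mathbb R^d}(\nu\wedge u)\,dy,\qquad v(u)=a+\frac1{2d}\int_{\mathbb R^d}|y|^2(\nu-u)_+\,dy .$$
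Put $K(r)=k(\nu(r))$ and $V(r)=v(\nu(r))$. Both are finite.

The first term of our estimate is a damped version of $t\nu(r)$:
$$J(t,r)=t\int_0^{\nu(r)}e^{-tk(u)}\Big(1+\frac{tv(u)}{\rho(u)^2}\Big)^{-d/2}du .$$
The second describes the best way to cover distance $r$ in equal steps, each made either by diffusing or by one jump:
$$W(t,r)=\max_{n\in\{1,2,\dots\}}e^{-n}\,q\Big(\frac tn,\frac rn\Big)^n,\qquad q(t,s)=\begin{cases}1,&tV(s)\ge s^2,\\ 1\wedge ts^d\nu(s),&tV(s)<s^2.\end{cases}$$
Finally, let
$$F(t,r)=J(t,r)+\frac{e^{-tK(r)}\,W(t,r)}{(r^2+tV(r))^{d/2}} .$$

**Theorem 1.** There is a constant $C=C(d)\ge1$ such that, for every isotropic unimodal Lévy process and all $t,r>0$,
$$C^{-1}F(t,Cr)\le p_t(r)\le C\,F(t,r/C).$$

In particular, Theorem 1 applies to every subordinate Brownian motion. The dilation of $r$ plays the role of the constants $a_L,a_U$ in (2). Time is not rescaled.

The next theorem has no dilation. Its hypothesis is one-sided and concerns only the radius at which the kernel is evaluated.

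**Theorem 2.** Let $r>0$ and $A,N\ge1$. Suppose that
$$\nu(s)\le A(r/s)^N\nu(r)\qquad\text{for }0<s\le r.\tag{D}$$
Then for all $t>0$, with constants depending only on $d,A,N$,
$$p_t(r)\asymp J(t,r)+e^{-tK(r)}g_{tV(r)}(r).\tag{3}$$
In particular,
$$p_t(r)\asymp t\nu(r)+g_{tV(r)}(r)\qquad\text{if }t\psi(1/r)\le1.\tag{4}$$

Condition (D) allows order $0$, order $2$, a Gaussian component, finite Lévy measures, and polynomial tails of any order.

**Theorem 3.** Let $X$ be a subordinate Brownian motion, with any drift $a\ge 0$, and let $t\phi(r^{-2})\le1$.

(a) If (D) holds, then $p_t(r)\asymp t\nu(r)+g_{t\phi'(r^{-2})}(r)$, with constants depending only on $d,A,N$.

(b) If $\phi$ is unbounded and $\nu(r)\ge c_*r^{-d}H(r^{-2})$ with $c_*>0$, then, with constants depending only on $d,c_*$,
$$p_t(r)\asymp tr^{-d}H(r^{-2})+\phi^{-1}(1/t)^{d/2}\exp\Big(-\frac14r^2\phi^{-1}(1/t)\Big).\tag{5}$$

(c) Under (1) there are $M,c_*>0$ such that the hypotheses of (b) hold whenever $r^{-2}>\lambda_0:=M\lambda_L\vee\lambda_U$. Thus Mimica's theorem holds with $a_L=a_U=1/4$.

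(d) If (1) holds and $\inf_{\lambda>\lambda_0}H(\lambda)/\phi(\lambda)=0$, then the upper bound in (2) fails for every $a_U>1/4$, and the lower bound fails for every $a_L<1/4$.

To my knowledge, Theorem 1 is the first matching two-sided estimate valid for all subordinate Brownian motions, and (5) is new even for Mimica's examples. Our proofs use translation invariance, so they do not cover the non-Lévy processes of [BKKL1, BKKL2, CKW].

**Sources of ideas.** The slicing in Section 2 combines Khinchine's representation of unimodal laws as mixtures of uniform laws with the usual removal of a compound Poisson part. The term $W$ was inspired by the universal moment and tail estimates for independent sums of Latała [L] and of Hitczenko and Montgomery-Smith [HM]. Section 3 uses standard chaining and the stopping argument behind the Hoffmann-Jørgensen inequality. Estimate (4) is a uniform, non-asymptotic relative of the "Gaussian plus one big jump" theorems of Nagaev and Rozovskii for one-dimensional random walks; see [BBY] for these and for local versions. Lemma 7 uses Cramér's exponential tilting. None of these estimates is used in the proofs.

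## 2. Slicing the Lévy density

In Sections 2 and 3 all constants depend only on $d$.

**Normalization.** Fix $t,r>0$ and replace $X_s$ by $X_{ts}/r$. This replaces $a$ by $ta/r^2$ and $\nu$ by $tr^d\nu(r\,\cdot)$. For the new process, the quantities
$$p_1(s),\quad K(s),\quad V(s),\quad J(1,1),\quad W(1,1)$$
equal, respectively, the old quantities
$$r^dp_t(rs),\quad tK(rs),\quad tV(rs)/r^2,\quad r^dJ(t,r),\quad W(t,r).$$
Condition (D) at $r$ becomes condition (D) at $1$. It therefore suffices to treat $t=r=1$. We write
$$\varepsilon=\nu(1),\quad \tau=V(1),\quad K=K(1),\quad J=J(1,1),\quad W=W(1,1).$$
Let $Y$ be the unimodal process with Gaussian coefficient $a$ and Lévy density $(\nu-\varepsilon)_+$. Its jumps have length at most $1$. Let $f$ be the density of $Y_1$ away from $0$.

We say that a random vector $U$ is *of type* $(\eta,\sigma)$ if it is the time-one value of a unimodal process whose Lévy density $\nu_0$ vanishes outside $B_\eta$ and whose Gaussian coefficient $a_0$ satisfies
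$$a_0+\frac1{2d}\int|y|^2\nu_0\,dy=\sigma .$$
In that case $U/\eta$ is of type $(1,\sigma/\eta^2)$. The vector $Y_1$ is of type $(1,\tau)$. We denote first coordinates by a superscript $(1)$.

**Lemma 4.** Let $U$ be of type $(1,\sigma)$, with density $f_U$ away from $0$.

(a) For all $x$, $\ \mathbb P(|x-U|\le1)\lesssim(1+\sigma)^{-d/2}$.

(b) For $|x|\le1$, $\ \mathbb P(|x-U|\le1)\gtrsim(1+\sigma)^{-d/2}$.

(c) If $\sigma\ge1$, then $\mathbb P(U^{(1)}\ge1)\ge1/28$ and $f_U(1)\asymp\sigma^{-d/2}$.

*Proof.* (a) Fix a Schwartz function $\chi\ge\mathbf 1_{B_1}$ whose Fourier transform is supported in $B_1$. Since $1-\cos z\ge z^2/4$ for $|z|\le1$, the characteristic exponent of $U$ is at least $\sigma|\xi|^2/2$ on $B_1$. Fourier inversion gives
$$\mathbb E\chi(x-U)\lesssim\int_{B_1}e^{-\sigma|\xi|^2/2}d\xi\lesssim(1+\sigma)^{-d/2}.$$

(b) We have $\mathbb E|U|^2=2d\sigma$, so $\mathbb P(|U|\le L)\ge1/2$ for $L^2=4d(1+\sigma)$. By unimodality, $\mathbb P(|U|\le1)\ge L^{-d}/2$. If $|y|\le1$ and $x\cdot y\ge|x||y|/2$, then
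$$|x-y|^2\le|x|^2+|y|^2-|x||y|\le1.$$
By isotropy, these $y$ carry at least a fixed fraction of the mass of $B_1$.

(c) We have $\mathbb E(U^{(1)})^2=2\sigma$ and
$$\mathbb E(U^{(1)})^4=12\sigma^2+\int y_1^4\,\nu_0\,dy\le12\sigma^2+2\sigma\le14\sigma^2.$$
The Paley–Zygmund inequality gives $\mathbb P(|U^{(1)}|\ge\sqrt\sigma)\ge1/14$, and the first claim follows by symmetry.

By Chebyshev's inequality we then have $\mathbb P(\sqrt\sigma\le|U|\le\sqrt{56d\sigma})\ge1/28$. Hence $f_U(1)\ge f_U(\sqrt\sigma)\gtrsim\sigma^{-d/2}$. The reverse bound follows from (a) with $x=0$. ∎

**Proposition 5.** For all $s>0$ we have $p_1(s)=e^{-K}f(s)+R(s)$, where $0\le R(s)\lesssim J$ for all $s$, and $R(s)\asymp J$ for $s\le1$. Moreover,
$$\varepsilon e^{-K}(1+\tau)^{-d/2}\lesssim J\le\varepsilon.\tag{6}$$

*Proof.* For $0\le u\le\varepsilon$, let $X^u$ be the time-one value of the process with Gaussian coefficient $a$ and Lévy density $(\nu-u)_+$. Fix $\xi$ and put
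$$\Phi(u)=e^{-k(u)}\,\mathbb Ee^{i\xi\cdot X^u}=\exp\Big(-\psi(|\xi|)-\int e^{i\xi\cdot y}(\nu\wedge u)\,dy\Big).$$
Away from the origin, $\nu\wedge u=\int_0^u\mathbf 1_{B_{\rho(w)}}dw$. Thus $\Phi$ is absolutely continuous and
$$\Phi(0)=\Phi(\varepsilon)+\int_0^\varepsilon\Phi(u)\int_{B_{\rho(u)}}e^{i\xi\cdot y}\,dy\,du .$$
By uniqueness of Fourier transforms,
$$\mathbb P(X_1\in dx)=e^{-K}\mathbb P(Y_1\in dx)+R(x)\,dx,\qquad R(x)=\int_0^\varepsilon e^{-k(u)}\,\mathbb P\big(|x-X^u|\le\rho(u)\big)\,du.\tag{7}$$

The probability in the integrand is $\mathbb P(X^u=0)\mathbf 1_{B_{\rho(u)}}(x)$ plus a continuous radial function. By dominated convergence, $R$ is left-continuous in $|x|$. The identity between the densities therefore holds at every $s>0$.

For $0<u\le\varepsilon$, the vector $X^u$ is of type $(\rho(u),v(u))$, and $1\le\rho(u)<\infty$. Parts (a) and (b) of Lemma 4, applied to $X^u/\rho(u)$, give the stated bounds on $R$.

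The bound $J\le\varepsilon$ is clear. For the other bound in (6), note that $X$ is the sum of $Y$ and an independent compound Poisson process with Lévy density $\nu\wedge\varepsilon$, of total mass $K$. By (7), $R(x)dx$ is the law of $X_1$ restricted to the event that this compound Poisson process jumps by time $1$. Keeping only the event of exactly one jump gives
$$R(x)\ge e^{-K}\varepsilon\,\mathbb P(|x-Y_1|\le1)\quad\text{for a.e. }x.$$
Now use Lemma 4(b) and $R\lesssim J$. ∎

## 3. Proof of Theorem 1

By the normalization and the monotonicity of $p_1$, it suffices to find $s_0,s_1>0$, depending only on $d$, such that
$$p_1(s_1)\lesssim F(1,1)\lesssim p_1(s_0).$$
Put $q_n=q(1/n,1/n)$, so that
$$q_n=\begin{cases}1,&nV(1/n)\ge1,\\ 1\wedge n^{-d-1}\nu(1/n),&nV(1/n)<1.\end{cases}$$

If $\tau\ge1$, then $q_1=1$ and $W=1/e$. Proposition 5 and Lemma 4(c) give $p_1(1)\asymp F(1,1)$. From now on assume $\tau<1$, so that
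$$F(1,1)\asymp J+e^{-K}W .$$

### Upper bound

Let $m\ge1$ be an integer with $W<e^{-m}$. For $n\le m$ we have $q_n<e^{1-m/n}\le1$. Therefore
$$V(1/m)<1/m,\qquad \nu(1/n)\le n^{d+1}e^{1-m/n}\quad(1\le n\le m).\tag{8}$$

Take $\theta=m/2$. Since $Y$ has bounded jumps, [Sa, Theorem 25.17] gives
$$\log\mathbb Ee^{\theta Y_1^{(1)}}=a\theta^2+\int(\cosh\theta y_1-1)(\nu-\varepsilon)_+\,dy .$$
We use the inequality
$$(\nu-\varepsilon)_+\le(\nu-\nu(1/m))_++(\nu\wedge\nu(1/m))\mathbf 1_{B_1}$$
and estimate three contributions by means of (8).

* The first summand vanishes outside $B_{1/m}$, and on that ball $\cosh\theta y_1-1\le\theta^2y_1^2$. Together with $a\theta^2$, it contributes at most $2\theta^2V(1/m)\le m/2$.
* On $B_{1/m}$, the second summand contributes $\lesssim m^{-d}\nu(1/m)\le m$.
* For $2\le n\le m$, the shell $1/n<|y|\le1/(n-1)$ has volume $\lesssim n^{-d-1}$. On it, $\nu\le\nu(1/n)$ and $\cosh\theta y_1\le e^{m/n}$. So the second summand contributes $\lesssim1$ on each of these $m-1$ shells.

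Hence $\log\mathbb Ee^{\theta Y_1^{(1)}}\le C_1m$ with $C_1=C_1(d)$. For $L=2(C_1+1)$, Markov's inequality gives
$$\mathbb P(Y_1^{(1)}\ge L)\le e^{-m}.$$
This also holds trivially for $m=0$. Take the largest $m\ge0$ with $W<e^{-m}$, or let $m\to\infty$ if $W=0$. We obtain $\mathbb P(Y_1^{(1)}\ge L)\le eW$, and so
$$\mathbb P(|Y_1|\ge L\sqrt d)\le2deW.$$
Since $f$ is nonincreasing, $f(s_1)\lesssim W$ for $s_1=2L\sqrt d$. Proposition 5 now gives $p_1(s_1)\lesssim J+e^{-K}W$.

### Lower bound

Proposition 5 gives $J\lesssim p_1(1)$, so it remains to bound $e^{-K}W$. We may assume $W>0$. Choose $n$ with $W=e^{-n}q_n^n$, and put $s=1/n$.

Suppose first that $nV(s)<1$ and $\nu(s)\le2\varepsilon$. Then $W\le q_n\le2\varepsilon$, and (6) gives $e^{-K}W\lesssim J$, as required. We now exclude this case.

*Step 1: a single step.* We claim that, for some $M=M(d)\ge1$,
$$\mathbb P\big(Y^{(1)}_{1/n}\ge s/2\big)\ge e^{-M}q_n.\tag{9}$$
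We use the fact that adding an independent symmetric variable reduces an upper tail probability by a factor of at most $2$.

If $nV(s)\ge1$, then $Y_{1/n}$ has an independent summand with Gaussian coefficient $a/n$ and Lévy density $(\nu-\nu(s))_+/n$. After division by $s$, this summand is of type $(1,nV(s))$. By Lemma 4(c), the probability in (9) is at least $1/56$.

Otherwise $nV(s)<1$ and $\nu(s)>2\varepsilon$, so $(\nu-\varepsilon)_+\ge\nu(s)/2$ on $B_s$. The Lévy measure of $Y_{1/n}$ then gives the set
$$D=\{y\in B_s:|y_1|\ge s/2\}$$
mass at least $cs^d\nu(s)/n\ge cq_n$, where $c=c(d)\in(0,1]$. Thus $Y_{1/n}$ has an independent symmetric compound Poisson summand with jumps in $D$ and total intensity $cq_n\le 1$. With probability at least $cq_n/(2e)$, this summand consists of exactly one jump, and that jump has positive first coordinate. This proves (9).

*Step 2: chaining.* Let $\ell=\lceil n/M\rceil\le n$. Apply (9) on the first $\ell$ time intervals of length $1/n$, and use symmetry on the remaining interval. Since $\ell s/2\ge1/(2M)$, for $s_0=1/(4M)$ we get
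$$\mathbb P(|Y_1|>s_0)\ge\tfrac12e^{-M\ell}q_n^\ell\ge\tfrac12e^{-M}e^{-n}q_n^n\gtrsim W.\tag{10}$$

*Step 3: from the tail to the density.* Let $T=\inf\{t:|Y_t|>s_0\}$. The jumps of $Y$ have length at most $1$, so $|Y_T|\le2$ on $\{T<\infty\}$. Lévy's maximal inequality gives $\mathbb P(T<1)\le2\mathbb P(|Y_1|>s_0)$. For $t\le1$ we have $\mathbb E|Y_t|^2\le2d$. The strong Markov property and Chebyshev's inequality therefore give
$$\mathbb P(|Y_1|>2+\sqrt{8d})\le\mathbb P(T<1)\,\sup_{t\le1}\mathbb P(|Y_t|>\sqrt{8d})\le\tfrac12\mathbb P(|Y_1|>s_0).$$
By (10), the annulus $s_0<|y|\le2+\sqrt{8d}$ has probability $\gtrsim W$ under the law of $Y_1$. Hence $f(s_0)\gtrsim W$, and Proposition 5 gives $p_1(s_0)\gtrsim e^{-K}W$. ∎

## 4. Proof of Theorem 2

The first lemma shows that, once $\varepsilon$ is added, a Gaussian kernel is insensitive to perturbations of size any fixed positive power of $\varepsilon$.

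**Lemma 6.** Let $\theta\in(0,1]$ and $L\ge1$. Suppose that $\varepsilon,\sigma,\tau\ge0$ and $s\in[1/2,2]$ satisfy $|\sigma-\tau|+|s-1|\le L\varepsilon^\theta$. Then
$$\varepsilon+g_\sigma(s)\asymp\varepsilon+g_\tau(1),$$
with constants depending only on $d,\theta,L$.

*Proof.* The case $\varepsilon=0$ is trivial. The function $g_z(w)$ is bounded for $z\ge0$ and $w\in[1/2,2]$, so we may assume $0<L\varepsilon^{\theta/2}\le1/2$.

If $\tau\le\varepsilon^{\theta/2}$, then $\sigma\le2\varepsilon^{\theta/2}$. Since $g_z(w)\lesssim z^{2/\theta}$, both Gaussian terms are $\lesssim\varepsilon$.

Otherwise, $z\ge\varepsilon^{\theta/2}/2$ at every point $(z,w)$ of the segment joining $(\tau,1)$ to $(\sigma,s)$. On this segment the gradient of $\log g_z(w)$ is $O(\varepsilon^{-\theta})$. The segment has length at most $L\varepsilon^\theta$, so $g_\sigma(s)\asymp g_\tau(1)$. ∎

**Lemma 7.** There is $\eta_0=\eta_0(d)\in(0,1)$ with the following property. Let $U$ be of type $(\eta,\tau')$, with $0<\eta\le\eta_0$ and $\tau'\le1$. Put $\delta=\eta^{1/4}$, $\sigma=\tau'+\delta$ and $h(x)=\mathbb Eg_\delta(x-U)$. Then
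$$\tfrac12g_\sigma(x)\le h(x)\le2g_\sigma(x)\qquad\text{for }|x|\le2.$$

*Proof.* For $z\in\mathbb C^d$ write $z^2=\sum_jz_j^2$. We have $\mathbb Ee^{z\cdot U}=e^{\Lambda(z)}$, where
$$\Lambda(z)=a_0z^2+\int(\cosh(z\cdot y)-1)\,\nu_0\,dy=:\tau'z^2+E(z).$$
By Taylor's formula and isotropy, $|E(z)|\le2d\eta^2|z|^4$ whenever $\eta|z|\le1$.

Let $b=x/(2\sigma)$, so that $|b|\le1/\delta$, and put $z=b+i\xi$. Fourier inversion of $y\mapsto e^{b\cdot y}h(y)$ gives
$$h(x)=(2\pi)^{-d}\int e^{\Lambda(z)+\delta z^2-z\cdot x}\,d\xi .$$
Since $\sigma z^2-z\cdot x=-|x|^2/(4\sigma)-\sigma|\xi|^2$, this becomes
$$\frac{h(x)}{g_\sigma(x)}-1=\Big(\frac\sigma\pi\Big)^{d/2}\int e^{-\sigma|\xi|^2}\big(e^{E(z)}-1\big)\,d\xi.\tag{11}$$

For $|\xi|\le1/\delta$ and $\eta_0$ small, we have $\eta|z|\le2\eta^{3/4}\le1$, and so $|E(z)|\lesssim\eta^2\delta^{-4}=\eta$. This region contributes $O(\eta)$ to (11).

For every $\xi$ we have $\operatorname{Re}\Lambda(z)\le\Lambda(b)$, which means
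$$-\sigma|\xi|^2+\operatorname{Re}E(z)\le-\delta|\xi|^2+E(b).$$
As $\delta\le\sigma\le2$ and $E(b)=O(\eta)$, the remaining region contributes
$$\lesssim\int_{|\xi|>1/\delta}e^{-\delta|\xi|^2}d\xi\lesssim\delta^{-d/2}e^{-1/(2\delta)}.$$
Both contributions tend to $0$ with $\eta$, uniformly in $U$ and $x$. ∎

*Proof of Theorem 2.* Constants may now depend on $d,A,N$. After normalization, (D) reads $\nu(s)\le A\varepsilon s^{-N}$ for $s\le1$. By Proposition 5,
$$p_1(1)\asymp J+e^{-K}f(1).$$
If $\tau\ge1$, Lemma 4(c) gives $f(1)\asymp\tau^{-d/2}\asymp g_\tau(1)$, which proves (3).

Let $\tau<1$. By (6) we have $e^{-K}\varepsilon\lesssim J$, so it suffices to prove
$$\varepsilon+f(1)\asymp G:=\varepsilon+g_\tau(1).\tag{12}$$
If $\varepsilon=0$, then $\nu\equiv0$ and $f=g_\tau$. Also, $f(1)$ and $g_\tau(1)$ are bounded by a constant depending only on $d$. We may therefore assume $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(d,A,N)$ is as small as needed below.

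*Step 1: a second slicing.* Put
$$\eta=\varepsilon^{1/(2N)},\qquad\delta=\eta^{1/4},\qquad\kappa=\delta^{1/4}\le1/8 .$$
Write $Y_1=U+Z$ with independent summands. Here $U$ has Gaussian coefficient $a$ and Lévy density $(\nu-\nu(\eta))_+$, and $Z$ is compound Poisson with Lévy density
$$\nu_Z=\big((\nu\wedge\nu(\eta))-\varepsilon\big)_+ .$$
By (D), $\nu_Z\le A\varepsilon^{1/2}\mathbf 1_{B_1}$. Its total mass $m$ therefore satisfies $m\lesssim\varepsilon^{1/2}$, and in particular $m\le1$.

The vector $U$ is of type $(\eta,\tau')$ with $0\le\tau-\tau'\le m$. Let $\sigma$ and $h$ be as in Lemma 7. Note that $h$ is a radial nonincreasing probability density. Since $|\sigma-\tau|+\kappa\lesssim\varepsilon^{1/(32N)}$, Lemmas 6 and 7 give
$$\varepsilon+h(s)\asymp\varepsilon+g_\sigma(s)\asymp G\qquad\text{for }|s-1|\le\kappa.\tag{13}$$
Define the smoothed density
$$\tilde f(x)=\mathbb Eg_\delta(x-Y_1)=\mathbb Eh(x-Z).$$

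*Step 2: the lower bound.* Let $|x|=1+\kappa$. The ball of radius $\kappa$ about $x$ lies in $\{|y|\ge1\}$, so
$$e^{-m}h(1+\kappa)\le\tilde f(x)\le f(1)+g_\delta(\kappa).$$
Moreover,
$$g_\delta(\kappa)=(4\pi\delta)^{-d/2}\exp(-\delta^{-1/2}/4)\lesssim\delta^{8N}=\varepsilon.$$
By (13), $G\lesssim\varepsilon+f(1)$.

*Step 3: the upper bound.* Let $|x|=1-\kappa$. The ball of radius $\kappa$ about $x$ lies in $B_1$, and $\kappa^2\ge\delta$. Hence
$$\tilde f(x)\ge f(1)\int_{B_\kappa}g_\delta\,dy\gtrsim f(1).$$

If $j$ vectors have a sum of length at least $1/8$, then one of them has length at least $1/(8j)$. Thus $\nu_Z^{*j}(z)\le jm^{j-1}\nu(1/(8j))$ for $|z|\ge1/8$. On this set the density of $Z$ is therefore at most
$$\sum_{j\ge1}\frac{j\,m^{j-1}}{j!}\,A(8j)^N\varepsilon\lesssim\varepsilon .$$
Split $\mathbb Eh(x-Z)$ according to whether $Z=0$, $0<|Z|<1/8$ or $|Z|\ge1/8$. Since $\mathbb P(Z\ne0)\le m$ and $\int h=1$, we get
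$$\tilde f(x)\le h(1-\kappa)+m\,h(3/4)+C\varepsilon .$$
Because $2(3/4)^2>1$, we have $g_\sigma(3/4)^2\lesssim g_\sigma(1)$ uniformly in $\sigma>0$. Lemma 7 then gives
$$m\,h(3/4)\le m^2+h(3/4)^2\lesssim\varepsilon+g_\sigma(1).$$
By (13), $f(1)\lesssim G$. This proves (12), and hence (3).

*Step 4: proof of (4).* By monotonicity, $\varepsilon\lesssim\int_{B_1}|y|^2\nu\,dy$. Therefore
$$K+\tau\lesssim a+\int(1\wedge|y|^2)\,\nu\,dy\asymp\psi(1).$$
The last comparison is [BGR, Corollary 3], applied to the jump part; its constants depend only on $d$. If $\psi(1)\le1$, it follows that $e^{-K}\asymp1$ and, by (6), that $J\asymp\varepsilon$. So (3) reduces to (4). ∎

## 5. Proof of Theorem 3

The normalization replaces $\phi$ by $t\phi(\cdot/r^2)$. In (a) and (b) we may thus assume $t=r=1$ and $\phi(1)\le1$. In particular, $\int(1\wedge s)\,\mu(ds)\lesssim1$.

**(a)** By (4), $p_1(1)\asymp\varepsilon+g_\tau(1)$. We must replace $\tau$ by
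$$\phi'(1)=a+\int se^{-s}\mu(ds).$$
If $\varepsilon=0$, then $\mu=0$ and $\tau=\phi'(1)$. If $\varepsilon\ge1$, both Gaussian terms are $\lesssim\varepsilon$. So assume $0<\varepsilon<1$.

Put $w(s)=\frac1{2d}\int_{B_1}|y|^2g_s(y)\,dy$. Then $\tau=a+\int w\,d\mu+O(\varepsilon)$. We have $w(s)\lesssim s^{-d/2}$ and
$$0\le s-w(s)\le\frac1{2d}\int|y|^4g_s(y)\,dy\lesssim s^2.$$
Hence $|w(s)-se^{-s}|\lesssim s^2\wedge s^{-d/2}$.

Let $\eta=\varepsilon^{1/(2N)}$. For $s>\eta^2$ we have $s^{-d/2}\lesssim g_s(\eta)$. Using (D), we obtain
$$|\tau-\phi'(1)|\lesssim\varepsilon+\eta^2\int_{(0,\eta^2]}s\,\mu(ds)+\nu(\eta)\lesssim\varepsilon^{1/(2N)}.$$
Lemma 6 proves (a).

**(b)** We have
$$H(\lambda)=\int(1-e^{-\lambda s}-\lambda se^{-\lambda s})\,\mu(ds)\asymp\tilde H(\lambda):=\int\big(1\wedge(\lambda s)^2\big)\,\mu(ds).$$
Also $H(\lambda x)\le x^2H(\lambda)$ for $x\ge1$, by [M, Lemma 2.1].

Since $g_s(\rho)\lesssim\rho^{-d}(1\wedge s^2\rho^{-4})$, we get $\nu(\rho)\lesssim\rho^{-d}H(\rho^{-2})$ for all $\rho>0$. Together with the hypothesis, this gives $\varepsilon\asymp H(1)$. It also gives $\nu(\rho)\lesssim\rho^{-d-4}\varepsilon$ for $\rho\le1$. Thus (D) holds with $N=d+4$, and (a) applies.

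Let $\lambda=\phi^{-1}(1)\ge1$. For $1\le z\le\lambda$ we have both $H(z)\le z^2H(1)$ and $H(z)\le\phi(z)\le1$. Since $(\phi(z)/z)'=-H(z)/z^2$,
$$0\le\phi(1)-\frac1\lambda=\int_1^\lambda\frac{H(z)}{z^2}\,dz\le\int_0^\infty\big(H(1)\wedge z^{-2}\big)\,dz=2\sqrt{H(1)} .$$
As $\phi'(1)=\phi(1)-H(1)$ and $H(1)\le1$, it follows that $|\phi'(1)-1/\lambda|\lesssim\sqrt\varepsilon$. Part (a) and Lemma 6 give
$$p_1(1)\asymp H(1)+g_{1/\lambda}(1),$$
which is (5).

**(c)** By (1), $\phi\ge H$ is unbounded. For $M>1$, splitting the integral that defines $\tilde H$ gives
$$\tilde H(\lambda)\le M^{-2}\tilde H(M\lambda)+\mu\big([1/(M\lambda),M/\lambda]\big)+\tilde H(\lambda/M).$$
If $\lambda>M\lambda_L\vee\lambda_U$, then by (1) the first and last terms sum to at most $C(M^{\alpha_2-2}+M^{-\alpha_1})\tilde H(\lambda)$, with $C$ independent of $M$. Fix $M$ so large that this is at most $\tilde H(\lambda)/2$. Taking $\lambda=r^{-2}$ gives
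$$\mu\big([r^2/M,Mr^2]\big)\gtrsim H(r^{-2}).$$
For $s$ in this interval, $g_s(r)\gtrsim r^{-d}$. Hence $\nu(r)\gtrsim r^{-d}H(r^{-2})$.

**(d)** Choose $r_i$ with $r_i^{-2}>\lambda_0$ and $H(r_i^{-2})/\phi(r_i^{-2})\to0$. Fix $z\ge1$ and put $t_i=1/\phi(zr_i^{-2})$. Then
$$t_i\phi(r_i^{-2})\le1,\qquad t_iH(r_i^{-2})\to0,\qquad r_i^2\phi^{-1}(1/t_i)=z .$$
After multiplication by $r_i^d$, the right side of (5) tends to $z^{d/2}e^{-z/4}$, while (2) tends to $z^{d/2}e^{-cz}$. Letting $z\to\infty$ proves (d). ∎

## 6. Two examples

**Mimica's example.** Let $\phi(\lambda)=\lambda/\log(1+\lambda^{\beta/2})$ with $0<\beta<2$, and put $\ell=\log(1/r)$. Condition (1) holds [M]. For small $r$,
$$H(r^{-2})\asymp r^{-2}\ell^{-2},\qquad\phi'(r^{-2})=(\beta\ell)^{-1}+O(\ell^{-2}).$$
After normalization the error term is $O(\varepsilon)$. Theorem 3 and Lemma 6 give, for small $r$ and $t\phi(r^{-2})\le1$,
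$$p_t(r)\asymp\frac{t}{r^{d+2}\ell^2}+\Big(\frac\ell t\Big)^{d/2}\exp\Big(-\frac{\beta r^2\ell}{4t}\Big).$$

**Order zero and finite range.** Let $a=0$, $\nu(r)=r^{-d}\mathbf 1_{\{r\le1\}}$ and $\omega=|B_1|$. Then $v(u)\asymp\rho(u)^2$ for all $u>0$, and
$$k(u)=\omega u\quad(u\le1),\qquad k(u)=\omega(1+\log u)\quad(u\ge1).$$
For $r\le1/2$, Theorem 2 applies. Its Gaussian term is dominated by the part of $J$ with $r^{-d}/2\le u\le r^{-d}$. Thus, uniformly in $t>0$ and $0<r\le1/2$,
$$p_t(r)\asymp\frac t{(1+t)^{d/2}}\Big(\frac1{1+t}+e^{-\omega t}\int_1^{r^{-d}}u^{-\omega t}\,du\Big).$$
This one formula describes the power singularity at the origin for $t<1/\omega$, the logarithmic singularity at $t=1/\omega$, and the bounded kernel for $t>1/\omega$.

For $r>1$, condition (D) fails, but Theorem 1 still applies. Here $J(t,r)=K(r)=0$ and $V(r)=\omega/4$. For $n<r$, the quantity $q(t/n,r/n)$ is the indicator of $\{n\ge4r^2/(\omega t)\}$. For $n\ge r$, it is comparable to $1\wedge(t/n)$. Optimizing over $n$ gives
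$$F(t,r)=(r^2+\omega t/4)^{-d/2}e^{-I(t,r)},\qquad I(t,r)\asymp1+r\log(1+r/t).$$
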